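\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{mainTheorem}{Main Theorem}

\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\p{{\mathbb P}}
\def\K{{\mathbf K}}
\def\Crit{\mathrm{Crit}}

\title[Equidistribution with a prescribed target]{Equidistribution of Parameters With a Prescribed Target For Families of Endomorphisms of Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an algebraic family of endomorphisms of $\p^k$, we prove that the parameters at which the $n$-th iterate of a marked point hits a marked target equidistribute towards the $k$-th power of the bifurcation current of the point, whenever the target is not persistently exceptional. The same holds on products of projective spaces. This extends to all dimensions, and to complex coefficients, a theorem of Chio and Roeder.

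The proof counts the solutions in exponentially small polydisks, one inverse branch at a time. We deduce that Misiurewicz relations equidistribute towards every power of the bifurcation current, and that iterated preimages compute generalized Mahler measures on $\p^k$ over complex function fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be an irreducible complex quasi-projective variety and let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of endomorphisms of $\p^k$ of degree $d\geq2$. A \emph{marked point} is a morphism $a:\Lambda\to\p^k$. Its iterates $a_n(\lambda):=f_\lambda^n(a(\lambda))$ define its \emph{bifurcation current}
\[T_a:=\lim_{n\to+\infty}d^{-n}a_n^*\omega,\]
where $\omega$ is the Fubini--Study form. Given a second marked point $b$, the \emph{target}, the equation $a_n(\lambda)=b(\lambda)$ imposes $k$ conditions on $\lambda$, and one expects its solutions to be distributed according to $T_a^k$.

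When the family and the target are constant and $a$ is the identity of $\Lambda=\p^k$, this is the equidistribution of preimages. It holds exactly when $b$ is outside the \emph{exceptional set}, which is the largest totally invariant proper algebraic subset of $\p^k$ \cite{BD,DS1,DS2}. For general families in dimension one, the following is known (\cite[Theorem C]{CR}).

\begin{theorem}[Chio--Roeder]\label{tm:CR}
Assume that $k=1$, that $\Lambda$ is smooth, and that $\Lambda$, $f$, $a$ and $b$ are defined over $\overline{\mathbb Q}$. If $b$ is not persistently exceptional and $a_n\not\equiv b$ for every $n$, then $d^{-n}[a_n=b]$ converges to $T_a$.
\end{theorem}

The proof rests on Diophantine approximation on $\p^1$. In higher codimension, Dujardin \cite[Theorem 0.3]{Du} obtained equidistribution for several critical points of a family of rational maps, with constant targets outside a pluripolar set. Such a statement gives no information on a target chosen in advance, for instance a periodic point. In this article we solve the problem for every non-exceptional target. There are three differences with Theorem~\ref{tm:CR}.
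\begin{enumerate}
\item The dimension $k$ is arbitrary, and so are the complex coefficients.
\item The phase space may be a product of projective spaces, so that several relations can be imposed at once.
\item We do not assume that $\{a_n=b\}$ has the expected dimension. Components of excess dimension are discarded, and we show that no mass is lost in doing so.
\end{enumerate}

\medskip

From now on $X=\p^{k_1}\times\cdots\times\p^{k_q}$ and $k=k_1+\cdots+k_q$. Each $f_\lambda$ is a product of endomorphisms of degree $d$ of the factors, and $\omega$ is the sum of the Fubini--Study forms, scaled so that $\int_X\omega^k=1$. A marked point $b:\Lambda\to X$ is \emph{non-exceptional} if, for at least one parameter $\lambda$, each coordinate of $b(\lambda)$ is outside the exceptional set of the corresponding factor of $f_\lambda$. We denote by $Z_n(a,b)$ the cycle formed by the irreducible components of $\{a_n=b\}$ of codimension exactly $k$, with their multiplicities.

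\begin{mainTheorem}
Let $f$ be an algebraic family of endomorphisms of $X$ of degree $d\geq2$, parametrized by an irreducible complex quasi-projective variety $\Lambda$. Let $a$ and $b$ be marked points, with $b$ non-exceptional. Then
\begin{enumerate}
\item in the sense of currents on $\Lambda$,
\[\lim_{n\to+\infty}\frac{1}{d^{kn}}[Z_n(a,b)]=T_a^k;\]
\item if $\dim\Lambda=k$, the measure $T_a^k$ has finite mass, and the number of isolated solutions of $f_\lambda^n(a(\lambda))=b(\lambda)$, counted with multiplicity, is
\[d^{kn}\int_\Lambda T_a^k+o(d^{kn}).\]
\end{enumerate}
\end{mainTheorem}

The hypothesis on $b$ cannot be removed, as the example $f_\lambda(z)=z^d$, $a(\lambda)=\lambda$, $b=0$ shows. No independence between $a$ and $b$ is required. Taking $b=a$, or $b=a_l$ for a fixed $l$, gives the distribution of the parameters at which a non-exceptional marked point is periodic, or periodic after $l$ steps.

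\medskip

Our first application concerns the critical set. For a family of endomorphisms of $\p^k$, let $L(\lambda)$ be the sum of the Lyapunov exponents of the equilibrium measure of $f_\lambda$, and let $T_{\mathrm{bif}}:=dd^cL$. Berteloot, Bianchi and Dupont \cite{BBD} proved that Misiurewicz parameters, where the post-critical set crosses a repelling cycle of the Julia set, are dense in the support of $T_{\mathrm{bif}}$. With periodic points as targets, the next statement gives the distribution of such relations, in every codimension.

\begin{corollary}\label{cor:mis}
Let $f$ be an algebraic family of endomorphisms of $\p^k$ of degree $d\geq2$ over a smooth variety $\Lambda$, and let $b_1,\dots,b_q$ be non-exceptional marked points, with $1\leq q\leq\dim\Lambda$. Let $M_n$ be the cycle of codimension $q$ of the parameters such that $b_i(\lambda)\in f_\lambda^n(\Crit(f_\lambda))$ for all $i$, as defined in \S\ref{sec:mis}. Then
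\[\lim_{n\to+\infty}d^{-kqn}[M_n]=T_{\mathrm{bif}}^q.\]
\end{corollary}

The second application is arithmetic. Let $\K$ be the function field of a smooth complex projective curve and let $f$ be an endomorphism of $\p^k_\K$ of degree $d\geq2$. Denote by $\widehat h_f$ its canonical height. At a place $v$, denote by $\|\cdot\|_v$ the canonical metric and by $\mu_v$ the canonical measure on the Berkovich analytification.

\begin{corollary}\label{cor:mahler}
Let $b\in\p^k(\K)$ have a Zariski dense backward orbit, and let $P$ be a non-constant homogeneous polynomial over $\K$, with divisor $D$. Count preimages with multiplicity.
\begin{enumerate}
\item At every place $v$ of $\K$,
\[\lim_{n\to+\infty}\frac1{d^{kn}}\sum_{f^n(y)=b,\ P(y)\neq0}\log\|P(y)\|_v=\int\log\|P\|_v\,d\mu_v.\]
\item If $\widehat h_f(D)>0$ and $S$ is a finite set of places, then only $o(d^{kn})$ points of $f^{-n}(b)$ are $S$-integral with respect to $D$.
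\end{enumerate}
\end{corollary}

For $k=1$, item (1) is due to Szpiro and Tucker \cite{ST}, who also treat number fields and whose proof uses Roth's theorem.

Equidistribution in parameter spaces goes back to Levin \cite{Le}. Dujardin and Favre \cite{DF}, then Okuyama \cite{Ok}, studied the hypersurfaces on which a critical point of a rational map is periodic or preperiodic. Favre and Gauthier \cite{FG} treated post-critically finite polynomials by arithmetic methods. For families defined over a number field, the theorems of Yuan and Zhang \cite{YZ} and of Gauthier \cite{Ga} describe the Galois orbits of generic sequences of parameters of small height. They do not by themselves count the solutions of an equation, or prevent them from concentrating on a subvariety. Recently, Bianchi and He \cite{BH} and Ji and Xie \cite{JX} described marked orbits at typical parameters for bifurcation measures and proved transversality there. We do not use these results.

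\medskip

The proof of the Main Theorem consists of two inequalities. The first is global: the degree of $Z_n(a,b)$ is asymptotically at most $d^{kn}$ times the mass of $T_a^k$ (Proposition~\ref{prop:upper}). It comes from a logarithmic bound on the potentials at infinity, as in the comparison between heights and masses of Gauthier and Vigny \cite{GV1,GV2}. This is the only place where the family has to be algebraic.

The second inequality is local, and it is the heart of the paper: every cluster value of $d^{-kn}[Z_n(a,b)]$ dominates $T_a^k$ (Theorem~\ref{tm:lower}). Write $n=m+j$, where $m$ is a small fixed fraction of $n$. Even inside the bifurcation locus, most inverse branches of $f^j$ near $b$ are defined over a polydisk of parameters of exponentially small radius. We construct them by the method of Briend--Duval \cite{BD} and Dinh--Sibony \cite{DS1}. Each branch gives a preimage $y(\lambda)$ of $b(\lambda)$, and it remains to solve $a_m=y$. A volume argument going back to Gromov \cite{Gr}, used in parameter spaces in \cite{DGV}, shows that for most branches the set where $a_m$ is close to $y$ has very small connected components. The number of solutions in each component is therefore unchanged when $y$ is slightly translated. Finally, the average over translations is computed by Stokes' formula.

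\section{Families of endomorphisms with a marked target}

\subsection{Definitions and basic facts}

We normalize $dd^c$ by $dd^c\log|t|=\delta_0$, and we refer to \cite{De} for pluripotential theory. The polydisk of center $x$ and radius $r$ is $\D(x,r)$, and $\D^k$ is the unit polydisk. A \emph{standard chart} of $X$ is a product of standard affine charts of the factors. It is identified with $\C^k$, and its translations and homotheties extend to automorphisms of $X$.

Let $f(\lambda,x)=(\lambda,f_\lambda(x))$ be a holomorphic family of endomorphisms of $X$ as in the introduction, parametrized by a reduced irreducible complex space $\Lambda$. Let $\pi:\Lambda\times X\to\Lambda$ be the projection and let $\widehat\omega$ be the pull-back of $\omega$ to $\Lambda\times X$. Locally on $\Lambda$, the factors of $f_\lambda$ have homogeneous lifts $F_{i,\lambda}$, and $d^{-1}f^*\widehat\omega-\widehat\omega=dd^c\phi$, where $\phi$ is a constant multiple of
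\[\sum_{i=1}^q\log\frac{\|F_{i,\lambda}(x_i)\|}{\|x_i\|^d}.\]
Hence the forms $\widehat T_n:=d^{-n}(f^n)^*\widehat\omega$ converge to a current $\widehat T$ with continuous potentials, and
\begin{equation}\label{eq:green}
\widehat T_n=\widehat T+dd^c\phi_n,\qquad |\phi_n(\lambda,x)|\leq 2d^{-n}\sup_X|\phi(\lambda,\cdot)|.
\end{equation}
For a holomorphic marked point $a$, set $T_{a,n}:=d^{-n}a_n^*\omega$. By \eqref{eq:green}, the potentials of $T_{a,n}$ converge locally uniformly to those of $T_a$. So $T_{a,n}^k\to T_a^k$, and $T_a^k$ gives no mass to proper analytic subsets. If $\Lambda$ is singular, these products can be computed on a desingularization, and currents are tested in local embeddings.

\begin{definition}
The cycle $Z_n(a,b)$ is the sum of the irreducible components of codimension $k$ of $\{a_n=b\}$. The multiplicity of a component is the local degree of the map $a_n-b$, read in a chart, on a generic $k$-dimensional slice through a generic point of that component.
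\end{definition}

If $\dim\Lambda<k$, then $Z_n(a,b)$ and $T_a^k$ both vanish, so we assume $\dim\Lambda\geq k$. Conjugating $(f,a,b)$ by a holomorphic family of automorphisms of the factors changes neither $Z_n(a,b)$ nor $T_a$. On an open set where $b$ stays in a standard chart, we can thus assume that $b\equiv0$.

The only dynamical fact needed for the Main Theorem is the following one, see \cite{BD,DS1} and \cite[\S1.4]{DS2}.

\begin{theorem}[Briend--Duval, Dinh--Sibony]\label{tm:BD}
Let $g$ be an endomorphism of $\p^k$ of degree $d\geq2$ and let $x$ be outside its exceptional set. Then $d^{-kn}(g^n)^*\delta_x$ converges to the equilibrium measure of $g$, which gives no mass to proper algebraic subsets.
\end{theorem}

For $\ell\geq1$, we let $V_\ell\subset\Lambda\times X$ be the analytic set of pairs $(\lambda,x)$ such that $x$ is a critical value of $f_\lambda^\ell$.

\subsection{An inverse branch lemma}

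In this subsection $\Lambda$ is a ball of $\C^p$ and the family is defined near $\overline\Lambda$.

Suppose first that $X=\p^k$. Let $\Crit\subset\Lambda\times\p^k$ be the critical divisor, which has degree $e:=(k+1)(d-1)$ in each fiber. The divisor $W_i:=(f^i)_*\Crit$ has degree $ed^{(k-1)i}$ in each fiber, and $V_\ell$ is the union of the supports of $W_1,\dots,W_\ell$. Set
\[S_i:=d^{-ki}\pi_*\left([W_i]\wedge\widehat\omega^k\right)=\pi_*\left([\Crit]\wedge\widehat T_i^k\right).\]

\begin{lemma}\label{lm:pot}
We have $S_i=dd^cv_i$, where the functions $v_i$ are continuous and converge uniformly on $\Lambda$. The identity $S_i=dd^cv_i$ remains true when the family and $v_i$ are restricted to a line.
\end{lemma}

\begin{proof}
The divisor $W_i$ is defined by a homogeneous polynomial $N_{i,\lambda}$ which depends holomorphically on $\lambda$ and is non-zero for every $\lambda$. Since $\widehat\omega^{k+1}=0$, the Poincar\'e--Lelong formula shows that
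\[\lambda\longmapsto d^{-ki}\int_{\p^k}\log\frac{|N_{i,\lambda}(x)|}{\|x\|^{\deg N_{i,\lambda}}}\,\omega^k\]
is a potential of $S_i$, on $\Lambda$ and on every line. This function is continuous. Next, $S_{i+1}-S_i=dd^cw_i$ with
\[w_i:=\pi_*\Big((\phi_{i+1}-\phi_i)\,[\Crit]\wedge\sum_{t=0}^{k-1}\widehat T_{i+1}^t\wedge\widehat T_i^{k-1-t}\Big).\]
We have $|w_i|\leq ke\sup|\phi_{i+1}-\phi_i|=O(d^{-i})$. After adding pluriharmonic functions to the above potentials, we get $v_{i+1}-v_i=w_i$ for all $i$.
\end{proof}

We return to a general $X$. Let $U\subset\Lambda$ be a polydisk and let $B$ be a polydisk in a standard chart. An \emph{inverse branch} of $f^j$ over $U\times B$ is a holomorphic map $h:U\times B\to X$ with $f_\lambda^j(h(\lambda,z))=z$. Differentiating this identity shows that $f^j$ is a local biholomorphism at each point $(\lambda,h(\lambda,z))$. Thus the set of these points is open and closed in $f^{-j}(U\times B)$, and distinct branches give disjoint sets.

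The important point in the next lemma is that $C_0$ depends neither on the family nor on $\rho$. The last step of its proof is the extension argument of Sibony and Wong \cite{SW}.

\begin{lemma}\label{lm:branches}
There is a constant $C_0$, depending only on $p$, $X$ and $d$, with the following property. Assume that $\Lambda\times\D(0,\rho)$ is disjoint from $V_\ell$, where $0<\rho\leq1$. Let $\Lambda'\Subset\Lambda$ and $\gamma>0$. Then there is $\rho'>0$ such that, for all large $j$, all $r\leq d^{-\gamma j}$ and all $\lambda_0\in\Lambda'$, the map $f^j$ has at least
\[(1-C_0d^{-\ell})\,d^{kj}\]
inverse branches $h$ over $\D(\lambda_0,r)\times\D(0,\rho')$. Each of them takes its values in a standard chart, where its coordinates are bounded by $2$.
\end{lemma}

\begin{proof}
Taking products of branches reduces the statement to the case $X=\p^k$. Let $\theta>0$ be a small constant, to be fixed at the end in terms of the family only, and set $R:=r/\theta$. We work in the coordinates
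\[\xi:=\left(\frac{\lambda-\lambda_0}{R},\frac z\rho\right)\in\D^{p+k}.\]
The constants $C_1,C_2,C_3$ below depend only on $p$, $k$ and $d$.

\medskip

We first bound the volume of $W_i$ in $\D^{p+k}$. It is zero for $i\leq\ell$. In general, by Wirtinger's formula, it is the sum over the coordinate directions of the integral of the number of points of $W_i$ on the disks parallel to that direction. A direction $z_t$ contributes at most a dimensional constant times $ed^{(k-1)i}$, by B\'ezout's theorem. For a direction $\lambda_t$, fix the other coordinates of $\lambda$ and integrate in $z$. The Lebesgue measure of $\D(0,\rho)$ is bounded by a multiple of $\omega^k$. So we find at most a constant times $\rho^{-2k}d^{ki}$ times the mass of $dd^cv_i$ on a disk of radius $R$ of a line.

By Lemma~\ref{lm:pot}, the $v_i$ have a common modulus of continuity $\eta$ near $\overline{\Lambda'}$. Jensen's formula between the radii $R$ and $\sqrt R$ bounds the last mass by $2\eta(\sqrt R)/\log(1/R)$. Therefore
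\begin{equation}\label{eq:vol}
\sum_{i=1}^jd^{-ki}\,\mathrm{vol}(W_i\cap\D^{p+k})\leq C_1d^{-\ell}+C_1\rho^{-2k}\frac{j\,\eta(\sqrt R)}{\log(1/R)}\leq2C_1d^{-\ell}
\end{equation}
for large $j$, because $\log(1/R)\geq\gamma j\log d+\log\theta$.

\medskip

Choose $\xi_0\in\theta\D^{p+k}$ outside $W_1,\dots,W_j$. There are $d^{kj}$ germs of inverse branches of $f^j$ at $\xi_0$. Let $\Delta$ be the disk of center $\xi_0$ and radius $1/2$ in a complex line, and let $n_i(\Delta)$ be its intersection number with $W_i$. The set $\Crit\cap f^{-i}(\Delta)$ has at most $n_i(\Delta)$ points.

We lift $\Delta$ step by step. A lift by $f^{i-1}$ which avoids $f(\Crit)$ has $d^k$ disjoint lifts by $f$, and we discard the other ones. Since the lifts are disjoint, at most $n_i(\Delta)$ of them are discarded at step $i$. So the proportion of germs which do not extend along $\Delta$ is at most $\sum_{i\leq j}d^{-k(i-1)}n_i(\Delta)$. By Crofton's formula and \eqref{eq:vol}, the average of this sum over the lines through $\xi_0$ is at most $C_2d^{-\ell}$. Consequently, at least $(1-2C_2d^{-\ell})d^{kj}$ germs extend along a set of disks $\Delta$ of probability at least $1/2$.

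\medskip

Let $h$ be such a germ, and choose a holomorphic lift $\widetilde h$ of $h$ to $\C^{k+1}$ such that
\begin{equation}\label{eq:lift}
F_\lambda^j(\widetilde h(\xi))=(1,z).
\end{equation}
If $h$ extends along $\Delta$, so does $\widetilde h$, since a non-vanishing function on a disk has a $d^j$-th root. The difference $d^{-j}\log\|F^j_\lambda(x)\|-\log\|x\|$ is bounded uniformly in $j$, $\lambda$ and $x$. Hence \eqref{eq:lift} implies $M^{-1}\leq\|\widetilde h\|\leq M$, where $M$ depends only on the family.

Write $\widetilde h(\xi_0+\zeta)=\sum_sQ_s(\zeta)$ with $Q_s$ homogeneous of degree $s$. By Cauchy's estimates, $\|Q_s\|\leq2^sM$ on half of the unit sphere. For a scalar homogeneous polynomial $Q$ of degree $s$, the mean of $\log|Q|$ on the sphere is at least $\log\max|Q|-cs$, where $c$ depends only on the dimension. It follows that each coordinate of $Q_s$ is bounded by $C_3^sM$ on the whole sphere. Thus $\widetilde h$ extends to the ball of center $\xi_0$ and radius $1/(2C_3)$, where it still satisfies \eqref{eq:lift}.

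If $\theta$ is small in terms of $C_3$ and $M$, this ball contains $\theta\D^{p+k}$. Moreover, by Cauchy's estimates, the coordinate of $\widetilde h$ which is largest at $\xi_0$ stays larger than half of any other on $\theta\D^{p+k}$. The lemma follows with $\rho':=\theta\rho$ and $C_0:=2C_2$.
\end{proof}

\section{Degree and mass}

\subsection{Algebraicity bounds the degree from above}

In this subsection $f$, $a$ and $b$ are algebraic, and $\Lambda$ is a closed subvariety of an affine space, of dimension $k+s$. We assume that the lifts $F_{i,\lambda}$ have regular coefficients on $\Lambda$ and that $b\equiv0$. Every algebraic family is covered by finitely many Zariski open sets where this can be arranged. Set
\[\varrho(\lambda):=1+\tfrac12\log(1+\|\lambda\|^2)\qquad\text{and}\qquad\omega_\Lambda:=dd^c\varrho.\]

\begin{proposition}\label{prop:upper}
The measure $T_a^k\wedge\omega_\Lambda^s$ has finite mass, and
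\[\frac1{d^{kn}}\int_\Lambda[Z_n(a,b)]\wedge\omega_\Lambda^s\leq\int_\Lambda T_a^k\wedge\omega_\Lambda^s+O(d^{-n}).\]
\end{proposition}

\begin{proof}
Let $H$ be a generic affine subspace of codimension $s$. The points of $Z_n(a,b)\cap H$ are isolated solutions of $a_n=0$ on $\Lambda\cap H$, with the same multiplicities. An isolated solution of multiplicity $\nu$ gives $\nu$ distinct solutions of $a_n=z$ for generic small $z$. For generic $z$, the total number of solutions on $\Lambda\cap H$ is $\int_{\Lambda\cap H}(a_n^*\omega)^k$. Averaging over $H$, we get
\begin{equation}\label{eq:bezout}
d^{-kn}\int_\Lambda[Z_n(a,b)]\wedge\omega_\Lambda^s\leq\int_\Lambda T_{a,n}^k\wedge\omega_\Lambda^s.
\end{equation}

We now use the comparison principle in the following form. Let $\alpha$ and $\alpha'=\alpha+dd^cu$ be closed positive $(1,1)$-currents with continuous potentials, where $u$ is continuous and tends to $-\infty$ at infinity. Then
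\begin{equation}\label{eq:comparison}
\int_\Lambda(\alpha')^k\wedge\omega_\Lambda^s\leq\int_\Lambda\alpha^k\wedge\omega_\Lambda^s.
\end{equation}
Indeed, $\alpha+dd^c\max(u,-A)$ is positive, equals $\alpha'$ on $\{u>-A\}$, and equals $\alpha$ outside a compact set. One applies Stokes' formula and lets $A\to+\infty$.

The resultants of the $F_{i,\lambda}$ are invertible regular functions on $\Lambda$. Their inverses, like the coefficients of the $F_{i,\lambda}$, thus have polynomial growth, and so $|\phi|=O(\varrho)$. By \eqref{eq:green}, there is $C>0$ such that
\[T_{a,n}=T_a+dd^cu_n\quad\text{with}\quad|u_n|\leq Cd^{-n}\varrho\qquad\text{for all }n\geq0.\]
Applying \eqref{eq:comparison} with $u=-u_0-2C\varrho$ gives
\[\int_\Lambda(T_a+\omega_\Lambda)^k\wedge\omega_\Lambda^s\leq\int_\Lambda\big(a^*\omega+(2C+1)\omega_\Lambda\big)^k\wedge\omega_\Lambda^s,\]
which is finite because the graph of $a$ is algebraic. Applying \eqref{eq:comparison} with $u=u_n-2Cd^{-n}\varrho$ then gives
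\[\int_\Lambda T_{a,n}^k\wedge\omega_\Lambda^s\leq\int_\Lambda(T_a+2Cd^{-n}\omega_\Lambda)^k\wedge\omega_\Lambda^s=\int_\Lambda T_a^k\wedge\omega_\Lambda^s+O(d^{-n}).\]
We conclude with \eqref{eq:bezout}.
\end{proof}

\subsection{A target away from the critical values is hit often}

The next proposition is local, and holds for all holomorphic families. The constant $C_0$ is that of Lemma~\ref{lm:branches} for $p=k$, so it depends only on $X$ and $d$.

\begin{proposition}\label{prop:lower}
Assume that $\Lambda$ is a manifold of dimension $k$ and that the graph of $b$ is disjoint from $V_\ell$. Then, for every smooth function $\chi\geq0$ with compact support,
\[\liminf_{n\to+\infty}\frac1{d^{kn}}\langle[Z_n(a,b)],\chi\rangle\geq(1-C_0d^{-\ell})\int_\Lambda\chi\,T_a^k.\]
\end{proposition}

\begin{proof}
We may assume that $C_0d^{-\ell}<1$. By a partition of unity, we may also assume that $\Lambda$ is a ball of $\C^k$, that all the data are defined near $\overline\Lambda$, that $b\equiv0$, and that $\Lambda\times\D(0,\rho)$ is disjoint from $V_\ell$. Let $\beta$ be the Euclidean K\"ahler form of $\C^k$, and let $\Lambda'\Subset\Lambda$ be a neighborhood of the support of $\chi$. For large $n$, set
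\[m:=\left\lfloor\frac n{4k}\right\rfloor,\qquad j:=n-m,\qquad r:=d^{-n/(16k^2)}.\]

Fix $\lambda_0\in\Lambda'$ and write $U:=\D(\lambda_0,4r)$ and $U':=\D(\lambda_0,2r)$. Lemma~\ref{lm:branches} provides a polydisk $B=\D(0,\rho')$, independent of $n$ and $\lambda_0$, and a set $\mathcal H$ of at least $(1-C_0d^{-\ell})d^{kj}$ inverse branches of $f^j$ over $U\times B$. In the rest of this subsection, $C$ denotes constants which do not depend on $n$, $\lambda_0$ or $h\in\mathcal H$. The sets
\[\Omega_h:=\{\lambda\in U:\ a_n(\lambda)\in B\ \text{ and }\ a_m(\lambda)=h(\lambda,a_n(\lambda))\},\qquad h\in\mathcal H,\]
are pairwise disjoint, and each of them is open and closed in $U\cap a_n^{-1}(B)$.

For $h\in\mathcal H$, let $y_h(\lambda):=h(\lambda,0)$, read in the chart given by Lemma~\ref{lm:branches}. The maps $f_\lambda$ are uniformly Lipschitz. So there is a constant $A>1$ such that, with $\tau:=A^{-n}$, the map $f_\lambda^j$ sends $\D(y_h(\lambda),\tau)$ into $\frac12B$ for all $\lambda\in U$. By connectedness, $x=h(\lambda,f_\lambda^j(x))$ on this polydisk. Define a holomorphic map $\Phi_h:U\to X$ by
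\[\Phi_h(\lambda):=\frac{a_m(\lambda)-y_h(\lambda)}{\tau},\]
where $x\mapsto(x-y_h(\lambda))/\tau$ is viewed as an automorphism of $X$. Then
\begin{equation}\label{eq:Oh}
O_h:=U'\cap\Phi_h^{-1}(\D^k)\subset\Omega_h\cap a_n^{-1}(\tfrac12B).
\end{equation}
Fix a smooth probability volume form $\sigma$ with compact support in $\D^k$. We need two lemmas.

\begin{lemma}\label{lm:small}
For all but at most $Cd^{kj}/n$ branches $h\in\mathcal H$, every connected component of $O_h$ has diameter at most $Cnd^{-n/4}$.
\end{lemma}

\begin{lemma}\label{lm:stokes}
For every $h\in\mathcal H$, we have $\int_{U'}\Phi_h^*\sigma\leq Cd^{km}$. Moreover, for every smooth function $\psi$ with compact support in $U'$,
\[\left|\int\psi\,\Phi_h^*\sigma-d^{km}\int\psi\,T_{a,m}^k\right|\leq Cn\,d^{(k-1)m}\,r^2\|\psi\|_{\mathcal C^2}.\]
\end{lemma}

Their proofs are given below, once the proposition has been deduced from them. Let $\psi\geq0$ be supported in $\D(\lambda_0,r)$, with $\|\psi\|_{\mathcal C^t}\leq Cr^{-t}$ for $t\leq2$. Let $h$ satisfy the conclusion of Lemma~\ref{lm:small}, and let $O$ be a component of $O_h$ which meets the support of $\psi$.

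Since $nd^{-n/4}=o(r)$, we have $O\Subset U'$. Hence $\Phi_h:O\to\D^k$ is proper. Its fibers are compact analytic subsets of a domain of $\C^k$, so it is a finite branched cover. Its degree is equal to $\int_O\Phi_h^*\sigma$, and also to the number of zeros of $\Phi_h$ in $O$. Now $f^j$ is a local biholomorphism along the graph of $y_h$, and it sends this graph to $U\times\{0\}$. Thus these zeros are isolated solutions of $a_n=0$, with the same multiplicities.

The oscillation of $\psi$ on $O$ is at most $Cnd^{-n/4}r^{-1}$. Summing over the components $O$, we see that the solutions lying in $O_h$ contribute at least
\[\int\psi\,\Phi_h^*\sigma-Cnd^{-n/4}r^{-1}\int_{U'}\Phi_h^*\sigma\]
to $\langle[Z_n(a,b)],\psi\rangle$. The sets $O_h$ are disjoint by \eqref{eq:Oh}. We sum over $h$ and apply Lemma~\ref{lm:stokes} to get
\begin{equation}\label{eq:box}
\frac{\langle[Z_n(a,b)],\psi\rangle}{d^{kn}}\geq\Big(1-C_0d^{-\ell}-\frac Cn\Big)\int\psi\,T_{a,m}^k-Cn\left(d^{-m}+d^{-n/4}r^{-1}\right).
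\end{equation}

A partition of unity at scale $r$ writes $\chi$ as a sum of $O(r^{-2k})$ such functions $\psi$, with centers $\lambda_0\in\Lambda'$. Since $r^{-2k}=d^{n/(8k)}$ and $r^{-2k-1}\leq d^{3n/16}$, the last terms of \eqref{eq:box} add up to
\[O\left(nd^{-n/(8k)}+nd^{-n/16}\right).\]
This tends to $0$, and $T_{a,m}^k\to T_a^k$ because $m\to+\infty$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:small}]
Consider the rescaled graph
\[\Gamma_h:=\left\{\left(d^{n/2}\lambda,\ a_n(\lambda)/\rho'\right):\ \lambda\in\Omega_h\right\}.\]
As $\Omega_h$ is open and closed in $U\cap a_n^{-1}(B)$, this is a closed submanifold of dimension $k$ of $(d^{n/2}U)\times\D^k$. The sets $\Omega_h$ are disjoint and the potentials of the $T_{a,n}$ are uniformly bounded near $\overline\Lambda$. So the Chern--Levine--Nirenberg inequality gives
\[\sum_{h\in\mathcal H}\mathrm{vol}(\Gamma_h)\leq C\int_\Lambda(d^n\beta+a_n^*\omega)^k=Cd^{kn}\int_\Lambda(\beta+T_{a,n})^k\leq Cd^{kn}.\]
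Therefore $\mathrm{vol}(\Gamma_h)\leq nd^{km}$ for all but $Cd^{kj}/n$ branches.

Take such a branch, and a component of $O_h$ of diameter $\delta$. Being connected, it contains at least $\frac12\delta d^{n/2}$ points at mutual distance at least $d^{-n/2}$. The balls of radius $1/2$ centered at the corresponding points of $\Gamma_h$ are disjoint. They are contained in $(d^{n/2}U)\times\D^k$, by \eqref{eq:Oh} and because $d^{-n/2}\leq r$. By Lelong's inequality, the volume of $\Gamma_h$ in each of them is bounded below by a positive constant depending only on $k$. We conclude that
\[\delta\leq Cnd^{km-n/2}\leq Cnd^{-n/4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:stokes}]
On each factor of $X$, the automorphism $x\mapsto(x-y_h(\lambda))/\tau$ is given by a matrix which is holomorphic in $\lambda$. This matrix and its inverse have norm at most $C/\tau$. Hence
\[\Phi_h^*\omega=a_m^*\omega+dd^cu\quad\text{on }U,\qquad\text{with $u$ smooth and }|u|\leq Cn.\]
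Since $n\leq Cd^m$, the positive form $\alpha:=\Phi_h^*\omega+a_m^*\omega$ has a potential on $U$ bounded by $Cd^m$. The Chern--Levine--Nirenberg inequality, rescaled to the pair $U'\Subset U$, gives
\begin{equation}\label{eq:cln}
\int_{U'}\alpha^k\leq Cd^{km}\qquad\text{and}\qquad\int_{U'}\alpha^{k-1}\wedge\beta\leq Cd^{(k-1)m}r^2.
\end{equation}
The first assertion follows, as $\sigma\leq C\omega^k$.

The forms $\sigma$ and $\omega^k$ have the same integral on $X$. So $\sigma=\omega^k+dd^c\Theta$, where $\Theta$ is a smooth real $(k-1,k-1)$-form, and $-C\omega^{k-1}\leq\Theta\leq C\omega^{k-1}$. We obtain
\[\Phi_h^*\sigma-(a_m^*\omega)^k=dd^c\Big(\Phi_h^*\Theta+u\sum_{t=0}^{k-1}(\Phi_h^*\omega)^t\wedge(a_m^*\omega)^{k-1-t}\Big).\]
The form in parentheses lies between $-Cn\alpha^{k-1}$ and $Cn\alpha^{k-1}$. The second assertion now follows from Stokes' formula and \eqref{eq:cln}.
\end{proof}

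\section{The equidistribution property}

\subsection{Non-exceptional targets and the Main Theorem}

A non-exceptional target may well be a critical value. We replace it with its preimages of high order, most of which are not.

\begin{theorem}\label{tm:lower}
Let $f$ be a holomorphic family of endomorphisms of $X$ over a reduced irreducible complex space $\Lambda$. Let $a$ and $b$ be holomorphic marked points, with $b$ non-exceptional. Then every cluster value $R$ of the sequence $d^{-kn}[Z_n(a,b)]$ satisfies $R\geq T_a^k$.
\end{theorem}

\begin{proof}
Fix $0<\varepsilon<1$, and then $\ell$ with $C_0d^{-\ell}\leq\varepsilon$. Let $\lambda_\star$ be a parameter at which $b$ is not exceptional. By Theorem~\ref{tm:BD}, applied to each factor, there is $N$ such that at most $\varepsilon d^{kN}$ points of $f^{-N}(\lambda_\star,b(\lambda_\star))$, counted with multiplicity, lie in $V_\ell$.

Outside a proper analytic subset of $\Lambda$, we have a connected manifold $\Lambda^\circ$ over which the pull-back of the graph of $b$ by $f^N$ is locally of the form
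\[\sum_t\nu_t\,[\text{graph of }b_t],\qquad\sum_t\nu_t=d^{kN}.\]
Here the graphs are pairwise disjoint, and each of them is either contained in $V_\ell$ or disjoint from $V_\ell$. The total multiplicity of those contained in $V_\ell$ is constant on $\Lambda^\circ$. Letting $\lambda\to\lambda_\star$, we see that it is at most $\varepsilon d^{kN}$, because $V_\ell$ is closed and preimages vary continuously. Since local degrees multiply under composition, we have locally on $\Lambda^\circ$
\begin{equation}\label{eq:sum}
Z_n(a,b)=\sum_t\nu_t\,Z_{n-N}(a,b_t).
\end{equation}

Take any local coordinates $(\lambda',\lambda'')\in\C^k\times\C^s$ on $\Lambda^\circ$, and a test form $\Psi=\chi\,d\mathrm{vol}(\lambda'')$ with $\chi\geq0$. For almost every $\lambda''$, and for all $n$ and $t$, the slice of $Z_n(a,b_t)$ is the cycle of isolated solutions for the family restricted to that value of $\lambda''$. Indeed, a component of dimension larger than $s$ has no isolated point in a slice. The slices of $T_a^k$ are the corresponding measures for the restricted families, since the potentials are continuous. If the graph of $b_t$ avoids $V_\ell$, Proposition~\ref{prop:lower} and Fatou's lemma therefore give
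\[\liminf_{n\to+\infty}d^{-kn}\langle[Z_n(a,b_t)],\Psi\rangle\geq(1-\varepsilon)\langle T_a^k,\Psi\rangle.\]
Together with \eqref{eq:sum}, this yields $\langle R,\Psi\rangle\geq(1-\varepsilon)^2\langle T_a^k,\Psi\rangle$.

The coordinates being arbitrary, $R\geq(1-\varepsilon)^2T_a^k$ on $\Lambda^\circ$. The same holds on $\Lambda$, because $R$ is positive and $T_a^k$ gives no mass to $\Lambda\setminus\Lambda^\circ$. It remains to let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Cover $\Lambda$ by finitely many Zariski open sets to which Proposition~\ref{prop:upper} applies. It shows that the currents $d^{-kn}[Z_n(a,b)]$ have locally bounded mass on $\Lambda$. Let $R$ be a cluster value. By Theorem~\ref{tm:lower}, the current $R-T_a^k$ is positive. On each open set of the cover, Proposition~\ref{prop:upper} gives
\[\int R\wedge\omega_\Lambda^s\leq\int T_a^k\wedge\omega_\Lambda^s<+\infty.\]
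So $R-T_a^k$ has zero mass, and $R=T_a^k$. This proves (1).

Assume that $\dim\Lambda=k$. On each open set of the cover, (1) and Proposition~\ref{prop:upper} show that the total masses converge to the mass of the limit. The sequence of measures is thus tight on each of these sets, hence on $\Lambda$. This proves (2).
\end{proof}

\subsection{On the distribution of Misiurewicz relations}\label{sec:mis}

We use the notation of Corollary~\ref{cor:mis}. In $\Lambda\times(\p^k)^q$, the $q$ divisors $\{c_i\in\Crit(f_\lambda)\}$ intersect properly, in a cycle $\sum_Y\nu_YY$. The fibers of this cycle over $\Lambda$ have dimension $q(k-1)$, so every component $Y$ is mapped onto $\Lambda$ by $\pi$.

We view $Y$ as a parameter space for the product of $q$ copies of $f$, with marked points
\[a^Y(\lambda,c):=(c_1,\dots,c_q)\qquad\text{and}\qquad b^Y(\lambda,c):=(b_1(\lambda),\dots,b_q(\lambda)),\]
and we define
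\[M_n:=\sum_Y\nu_Y\,\pi_*Z_n(a^Y,b^Y).\]
This is a cycle of codimension $q$ in $\Lambda$. It counts each parameter according to the number of tuples of critical points with $f_\lambda^n(c_i)=b_i(\lambda)$ for all $i$, components of excess dimension being discarded.

\begin{proof}[Proof of Corollary~\ref{cor:mis}]
The target $b^Y$ is non-exceptional, provided that the $b_i$ are non-exceptional at a common parameter. To check this, note that by Theorem~\ref{tm:BD} a point is outside the exceptional set if and only if its backward orbit is Zariski dense. For given $N$ and $\delta$, the preimages of $b_i(\lambda)$ of order at most $N$ lie on a hypersurface of degree $\delta$ only for $\lambda$ in a closed algebraic subset of $\Lambda$. For each $\delta$, this subset is proper when $N$ is large. So $b_i$ is non-exceptional outside a countable union of proper subvarieties, and a common parameter exists.

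Since $\pi$ is proper, the Main Theorem now gives
\[d^{-kqn}[M_n]\longrightarrow\sum_Y\nu_Y\,\pi_*\big(T_{a^Y}^{kq}\big).\]
We identify the limit. The form $T_{a^Y,n}^{kq}$ is the restriction to $Y$ of the product of the pull-backs of $\widehat T_n^k$ by the $q$ projections. With the notation of Lemma~\ref{lm:pot}, we thus have
\[\sum_Y\nu_Y\,\pi_*\big(T_{a^Y,n}^{kq}\big)=S_n^q.\]
Indeed, this is Fubini's theorem over the dense Zariski open set where a desingularization of $\Crit$ is a submersion, and neither side charges proper analytic subsets.

By Lemma~\ref{lm:pot}, the currents $S_n$ converge to $\pi_*([\Crit]\wedge\widehat T^k)$, with locally uniform convergence of the potentials. This current is $dd^cL$ by the formula of Bassanelli and Berteloot \cite{BB}. Hence $S_n^q\to T_{\mathrm{bif}}^q$.
\end{proof}

\subsection{On a theorem of Szpiro and Tucker in higher dimension}

Let $\K=\C(\mathcal B)$, where $\mathcal B$ is a smooth projective curve, and use the notation of Corollary~\ref{cor:mahler}. If $F$ is a lift of $f$, then
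\[\log\|P(y)\|_v=\log|P(y)|_v-\deg P\cdot\lim_{n\to+\infty}d^{-n}\log\max_i|F^n(y)_i|_v.\]
A point $y$ is \emph{$S$-integral} with respect to $D$ if the closures of $y$ and of $D$ in $\mathcal B\times\p^k$ do not meet over $\mathcal B\setminus S$. We write $\mathcal D$ for the closure of $D$, and we do not divide $\widehat h_f(D)$ by the degree of $D$. We use two known results.

\begin{itemize}
\item[(a)] \emph{Equidistribution of small points} \cite{Gu}. For a place $v$, a continuous function $\psi$ on the Berkovich space and $\varepsilon>0$, there are $\eta>0$ and a proper closed subset $Z\subset\p^k_\K$ with the following property. If $y\notin Z$ and $\widehat h_f(y)<\eta$, the mean of $\psi$ on the Galois orbit of $y$ is within $\varepsilon$ of $\int\psi\,d\mu_v$. This is a restatement of the theorem for generic small nets.
\item[(b)] \emph{Two formulas for the height.} The function $\log\|P\|_v$ is $\mu_v$-integrable. If $\Lambda\subset\mathcal B$ is a non-empty Zariski open set over which $f$ is a family of endomorphisms, then
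\[\sum_v\int\log\|P\|_v\,d\mu_v=\widehat h_f(D)=\int_{\Lambda\times\p^k}[\mathcal D]\wedge\widehat T^k.\]
The first equality is the formula of Chambert-Loir and Thuillier \cite{CT,GH}, and the second is \cite[Theorem B]{GV1}.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:mahler}]
Enlarge $S$ so that it contains the given place and so that, over $\Lambda:=\mathcal B\setminus S$, the coefficients of $F$ and $P$ are regular, the resultant of $F$ does not vanish, and $P_\lambda\neq0$. For $v\in\Lambda$, the measure $\mu_v$ is then the Dirac mass at the Gauss point, and $\int\log\|P\|_v\,d\mu_v=0$.

For each $\delta$, some finite part of the backward orbit of $b$ lies on no hypersurface of degree $\delta$. This remains true after specialization at all but finitely many parameters. So $b(\lambda)$ has a Zariski dense backward orbit for all but countably many $\lambda$, and $b$ is non-exceptional. Specializing at such a parameter and using Theorem~\ref{tm:BD}, we also see that a proper closed subset of $\p^k_\K$ contains only $o(d^{kn})$ points of $f^{-n}(b)$.

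Let $I_{n,v}$ be the average appearing in (1). The points of $f^{-n}(b)$ have height $d^{-n}\widehat h_f(b)$. Apply (a) to $\max(\log\|P\|_v,-A)$ and let $A\to+\infty$. We find
\begin{equation}\label{eq:limsup}
\limsup_{n\to+\infty}I_{n,v}\leq\int\log\|P\|_v\,d\mu_v.
\end{equation}
For the opposite inequality we may assume that $P$ is irreducible. Indeed, passing from the factors of $P$ to their product removes $o(d^{kn})$ terms from each sum, and these terms are bounded from above.

For $v\in\Lambda$, the integer $-d^{kn}I_{n,v}$ is the intersection number over $v$ of $\mathcal D$ with the components of $f^{-n}(\text{graph of }b)$ which are not contained in $\mathcal D$. Apply the Main Theorem to the $k$-dimensional parameter space $\mathcal D\cap(\Lambda\times\p^k)$, with marked point $(\lambda,x)\mapsto x$ and target $(\lambda,x)\mapsto b(\lambda)$. Using (b), we get
\[\liminf_{n\to+\infty}\Big(-\sum_{v\in\Lambda}I_{n,v}\Big)\geq\int_{\Lambda\times\p^k}[\mathcal D]\wedge\widehat T^k=\widehat h_f(D).\]
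By the product formula, $\sum_{v\in\mathcal B}I_{n,v}=O(d^{-n})$. Therefore
\[\liminf_{n\to+\infty}\sum_{v\in S}I_{n,v}\geq\widehat h_f(D)=\sum_{v\in S}\int\log\|P\|_v\,d\mu_v.\]
Since $S$ is finite, this and \eqref{eq:limsup} prove (1).

For (2), let $P$ be arbitrary again. Assume that, along a subsequence, the proportion of $S$-integral points in $f^{-n}(b)$ tends to $t$. These points form a Galois invariant set. By the product formula, their contribution to $\sum_{v\in S}I_{n,v}$ tends to $0$. By the argument leading to \eqref{eq:limsup}, the other points contribute at most $(1-t)\widehat h_f(D)+o(1)$. The total tends to $\widehat h_f(D)>0$ by (1), so $t=0$.
\end{proof}

Suppose moreover that the number of Galois orbits in $f^{-n}(b)$ is bounded. It is then eventually constant, so each orbit contains a proportion of $f^{-n}(b)$ which is bounded below independently of $n$. Under the hypotheses of (2), the whole backward orbit of $b$ thus contains only finitely many $S$-integral points. This is the analogue, on $\p^k$ over $\K$, of a result of Sookdeo \cite{So} for $\p^1$ over number fields.

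\begin{thebibliography}{DGV}

\bibitem[BB]{BB} G. Bassanelli and F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\p^k$}, J. Reine Angew. Math. 608 (2007).

\bibitem[BBD]{BBD} F. Berteloot, F. Bianchi and C. Dupont, \emph{Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\p^k$}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[BH]{BH} F. Bianchi and Y. M. He, \emph{Dynamical regularization and the local geometry of bifurcation measures}, arXiv:2612.35111.

\bibitem[BD]{BD} J.-Y. Briend and J. Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\p^k(\C)$}, Publ. Math. IH\'ES 93 (2001).

\bibitem[CT]{CT} A. Chambert-Loir and A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

\bibitem[CR]{CR} I. Chio and R. K. W. Roeder, \emph{Chromatic zeros on hierarchical lattices and equidistribution on parameter space}, arXiv:1904.02195.

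\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[DGV]{DGV} H. De Th\'elin, T. Gauthier and G. Vigny, \emph{The bifurcation measure has maximal entropy}, Israel J. Math. 235 (2020).

\bibitem[DS1]{DS1} T.-C. Dinh and N. Sibony, \emph{Dynamique des applications d'allure polynomiale}, J. Math. Pures Appl. 82 (2003).

\bibitem[DS2]{DS2} T.-C. Dinh and N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem[Du]{Du} R. Dujardin, \emph{The supports of higher bifurcation currents}, arXiv:1202.3249.

\bibitem[DF]{DF} R. Dujardin and C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[FG]{FG} C. Favre and T. Gauthier, \emph{Distribution of postcritically finite polynomials}, Israel J. Math. 209 (2015).

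\bibitem[Ga]{Ga} T. Gauthier, \emph{Good height functions on quasi-projective varieties: equidistribution and applications in dynamics}, arXiv:2105.02479.

\bibitem[GV1]{GV1} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem[GV2]{GV2} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott property for regular polynomial automorphisms of the affine plane}, arXiv preprint, 2020.

\bibitem[Gr]{Gr} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).

\bibitem[Gu]{Gu} W. Gubler, \emph{Equidistribution over function fields}, Manuscripta Math. 127 (2008).

\bibitem[GH]{GH} W. Gubler and J. Hertel, \emph{Local heights of toric varieties over non-archimedean fields}, Publ. Math. Besan\c{c}on (2017).

\bibitem[JX]{JX} Z. Ji and J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[Le]{Le} G. M. Levin, \emph{On the theory of iterations of polynomial families in the complex plane}, J. Soviet Math. 52 (1990).

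\bibitem[Ok]{Ok} Y. Okuyama, \emph{Equidistribution of rational functions having a superattracting periodic point towards the activity current and the bifurcation current}, Conform. Geom. Dyn. 18 (2014).

\bibitem[SW]{SW} N. Sibony and P.-M. Wong, \emph{Some results on global analytic sets}, Lecture Notes in Math. 822, Springer, 1980.

\bibitem[So]{So} V. A. Sookdeo, \emph{Integer points in backward orbits}, J. Number Theory 131 (2011).

\bibitem[ST]{ST} L. Szpiro and T. J. Tucker, \emph{Equidistribution and generalized Mahler measures}, arXiv:math/0510404.

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}

\end{document}
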